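\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{fullpage,hyperref}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{conjecture}{Conjecture}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{rmk}{Remark}
\newtheorem{defn}{Definition}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\St}{\operatorname{St}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Hom}{\operatorname{Hom}}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\wH}{\widetilde H}
\newcommand{\st}{\mathrm{st}}

\begin{document}
\title{\bf Transfer and Functional Equations for Cusp Forms on $G_2$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\tableofcontents

\section{Introduction}

In this paper we prove the functional equation of the tensor product $L$ function $L(s,\pi\times\tau)$, where $\pi$ is any cuspidal representation of the split group $G_2(\A)$ and $\tau$ is any cuspidal representation of $GL_n(\A)$. Throughout, $F$ is a number field with adele ring $\A$. We do not assume that $\pi$ is generic. At every place, the local factors are those given by the local Langlands correspondence and the seven dimensional representation $\St$ of $G_2(\C)$.

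Our starting point is \cite{GH}, where Ginzburg and Hundley unfold a doubling integral on $E_8$ and compute its unramified factors. Their theorems give the meromorphic continuation of the partial $L$ function for $n=1$ and all $\pi$. Other integrals for $n=1$ are given in \cite{GuS,Se1}, and Segal \cite{Se2} proved the bound on poles conjectured in \cite{GH}. For generic $\pi$ the functional equation follows from the transfer to $GL_7$; see \cite{GRS,CKPSS,GS2}. For $n=1$ and modular forms of level one it is proved in \cite{CD}.

We do not use an integral representation. In section \ref{s:global} we attach to every $\pi$ in the discrete spectrum an isobaric representation $\Pi$ of $GL_8(\A)$ which matches $1\oplus\St\circ\phi_{\pi_v}$ at \emph{every} place $v$. Here $\phi_{\pi_v}$ is the Langlands parameter of $\pi_v$. The match always preserves $\gamma$ factors, and it is an equality of parameters when $\Pi$ is generic.

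In section \ref{s:seven} we remove the trivial summand, and so obtain a transfer to $GL_7$, in three cases:
\begin{itemize}
\item $\Pi$ is not generic, in which case we list the possibilities;
\item the partial standard $L$ function of $\pi$ does not vanish at $s=1$;
\item $\pi$ has a Steinberg component at one finite place.
\end{itemize}
In the last case the transfer is cuspidal and is compatible with the local Langlands correspondence at all places. The proof uses Eisenstein series on the parabolic subgroup of $E_8$ which appears in \cite{GH}, now with cuspidal data. Section \ref{s:L} contains the consequences for $L$ functions. A local calculation needed in section \ref{s:seven} is postponed to section \ref{s:sign}.

The closest earlier work is the following. Du, Peng and Wang \cite{DPW} compare the trace formula of $G_2$ with the triality twisted trace formula of $PGSO_8$. They state that the Satake parameters of a discrete representation of $G_2$ come from a parameter of $PGSO_8$, so the existence of $\Pi$ as a weak transfer should be credited to them. Our proof does not use their result. Gan \cite{Ga} used the same twisted formula for the adjoint lifting of $GL_3$; see also \cite{CG}, and \cite{Shi} for the general method. Takanashi \cite{T} proved the $p$-adic character identities on which we rely, and multiplicity formulas for representations coming from $PGL_3$ and $SO_4$. Further work on Arthur packets by Gan, Shin and Takanashi is announced there. What we add is the compatibility at all places, the functional equation, and the results on $GL_7$. The idea of excluding a global pole by local non-unitarity is due to Kim \cite{K}. The use of Weyl group types to test unitarity comes from \cite{BM,BC}.

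We use the stabilized twisted trace formula \cite{MW3} and Arthur's classification \cite{A2}, as completed in \cite{AG}. These results and \cite{T} depend on the twisted weighted fundamental lemma, proved by Halleck-Dub\'e \cite{HD}. We note that \cite{AG,HD,T} are recent preprints.

We fall short of the following case of Langlands functoriality.

\begin{conjecture}\label{conj}
Every cuspidal representation of $G_2(\A)$ has a transfer to $GL_7(\A)$.
\end{conjecture}

By theorem \ref{th2}, a counterexample would have generic $\Pi$, no Steinberg component, and a standard $L$ function with a simple zero at $s=1$. The shape of the Satake parameters cannot rule this out, because adjoint lifts from $GL_3$ have Satake parameters of the same shape.

\section{The Global Transfer}\label{s:global}

Write $G=G_2$ and $H=PGSO_8$, both split. Let $\theta$ be a pinned automorphism of $H$ of order three, and put $\wH=H\rtimes\theta$. The fixed points of $\theta$ in $\widehat H=Spin_8(\C)$ form $\widehat G$. The vector representation $V$ of $\widehat H$ restricts to $1\oplus\St$ on $\widehat G$.

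The elliptic endoscopic groups of $G$ are $G$, $SO_4$ and $PGL_3$. Those of $\wH$ are $G$, $SO_4$ and $SL_3$. All are split. In both lists the dual of $SO_4$ is the usual subgroup of $\widehat G$. The dual $PGL_3(\C)$ of $SL_3$ acts on $V$ by the adjoint representation. See \cite{Ga,DPW}.

\subsection{Local Parameters}
Fix a place $v$ and put $k=F_v$. To an irreducible representation $\sigma$ of one of our groups over $k$ we attach an eight dimensional representation $\rho(\sigma)$ of the Weil or Weil--Deligne group.
\begin{itemize}
\item For $G$ it is $1\oplus\St\circ\phi_\sigma$, with $\phi_\sigma$ as in \cite{GS1} when $k$ is $p$-adic.
\item For $GL_8$ and $SO_8$ it is the usual parameter.
\item For $H$ it is the parameter of any constituent of the pullback to $SO_8(k)$.
\item For endoscopic groups and Levi subgroups we compose with the embedding of dual groups.
\end{itemize}

We define the \emph{class} $[\rho]$ of a parameter $\rho$. If $k$ is $p$-adic, it is the representation $w\mapsto\rho(w,\operatorname{diag}(|w|^{1/2},|w|^{-1/2}))$ of the Weil group. If $k$ is archimedean, write $\rho(z)=z^\lambda\bar z^\mu$ on $\C^\times$. For $k=\C$ the class consists of the multisets of eigenvalues of $\lambda$ and of $\mu$. For $k=\R$ it consists of the multisets of eigenvalues of $\lambda$ and of $y=e^{\pi i\lambda}\rho(j)$.

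Writing $\rho=\bigoplus\rho_i|\cdot|^{e_i}$, with $\rho_i$ bounded on the Weil group and $e_i$ real, define the \emph{norm} by $\|\rho\|^2=\sum e_i^2\dim\rho_i$. We abbreviate $[\rho(\sigma)]$ and $\|\rho(\sigma)\|$ to $[\sigma]$ and $\|\sigma\|$. We need four known facts.

\begin{itemize}
\item[(L1)] For any parameter $\rho'$, the factor $\gamma(s,\rho\otimes\rho',\psi)$ depends on $\rho$ only through $[\rho]$.

This is standard for $p$-adic $k$. For $k=\R$, a $\gamma$ factor is that of a sum of characters with the same class. For a character and the usual $\psi$ it has the form $g(s+\lambda)(1-ye^{\pi is})$ with $g$ fixed. For $k=\C$, the factor of a character has the form $g_1(s+\lambda)g_2(s+\mu)$.

\item[(L2)] Every constituent of a representation parabolically induced from an irreducible $\sigma$ has class $[\sigma]$. The members of an Arthur packet of $SO_{2m}(k)$ have the class of the corresponding representation of $GL_{2m}(k)$.

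For the first statement see \cite{GS2} for $G$ and \cite[Corollary 5.5]{X} for orthogonal groups over $p$-adic fields, and \cite[Corollary 1.25]{ABV} over archimedean fields. The second follows from the first, because the relations of \cite[Theorem 2.2.1]{A2} express the packet in terms of standard characters of that class.

\item[(L3)] The constituents of a standard module other than its Langlands quotient have strictly smaller norm \cite[IV.4, XI.2]{BW}.

\item[(L4)] Every standard module of $GL_8(k)$ has a generic constituent, and an irreducible generic representation of $GL_8(k)$ is determined by its class \cite{Z,ABV}.
\end{itemize}

\subsection{Endoscopic Transfer}
Let $\D(X)$ be the span of the irreducible characters of $X(k)$, twisted when $X=\wH$. Let $\D^{\st}(X)$ be the stable subspace. For a class $\kappa$, let $p_\kappa$ be the projection onto the span of the irreducible characters of class $\kappa$. Let $\D_{\le r}$ be the span of the irreducible characters of norm at most $r$. By (L3) it is also spanned by the standard characters of norm at most $r$.

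For a parameter $\phi$ of $G$ or of an endoscopic group, let $\Theta_\phi$ be its stable standard character. This is the usual sum over the packet if $\phi$ is discrete, and is induced from a Levi subgroup otherwise. For $SO_4$, $SL_3$ and $PGL_3$ these characters form a basis of $\D^{\st}$ \cite{LL,HS}. Write $\Tr_{G'}:\D^{\st}(G')\to\D(\wH)$ for twisted transfer, with the Whittaker normalization. We use the following results.

\begin{itemize}
\item[(E1)] The $\Theta_\phi$ form a basis of $\D^{\st}(G)$. The transfer to $G$ of a character $\Theta_{\phi'}$ of $SO_4$ or $PGL_3$ is a combination of standard characters whose parameter is the image of $\phi'$.

\item[(E2)] $\Tr_G\Theta_\phi$ is a combination of twisted standard characters with $\rho=1\oplus\St\circ\phi$.

\item[(E3)] Transfer commutes with parabolic induction, and $\Tr_G$ is injective.

\item[(E4)] We have $\D(\wH)=\D_{\rm ell}\oplus\D_{\rm ind}$. Here $\D_{\rm ind}$ is spanned by the characters induced from proper twisted Levi subgroups. The space $\D_{\rm ell}$ has a basis of elliptic tempered characters, orthogonal for the elliptic inner product, each supported on the constituents of a single induced representation. Moreover $\D_{\rm ell}$ is the orthogonal sum, over $G'=G,SO_4,SL_3$, of the spans of the $\Tr_{G'}\Theta_{\phi'}$ with $\phi'$ discrete.
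\end{itemize}

For tempered parameters, the identities in (E1) and (E2) are the first main theorem of \cite{T} when $k$ is $p$-adic. They are due to Shelstad \cite{She} and Mezo \cite{Me} when $k$ is archimedean. They extend to all parameters by analytic continuation in the inducing data. The ordinary identities write each elliptic character of $G$ in terms of discrete $\Theta_\phi$ and transfers from proper endoscopic groups. Such transfers are orthogonal to stable elliptic characters \cite{A1}, and this gives the basis in (E1). For (E3) and (E4) see \cite[I.4.11, I.4.17, IV.3, XI]{MW3} and \cite{MW4}.

We do not know that $\Tr_{SL_3}$ preserves the class of a discrete series packet. The next lemma lets us avoid this question.

\begin{lem}\label{local}
There are linear maps $Q:\D(\wH)\to\D(\wH)$ and $\jmath:\D^{\st}(G')\to\D^{\st}(G)$, for $G'=SO_4,SL_3$, with the following properties.
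\begin{enumerate}
\item $Q\Tr_G=\Tr_G$ and $Q\Tr_{G'}=\Tr_G\jmath$.
\item The maps $Q$, $\jmath$, $\Tr_G$ and the ordinary transfers to $G$ commute with every $p_\kappa$ and preserve every $\D_{\le r}$. If $\Tr_GD\in\D_{\le r}$, then $D\in\D_{\le r}$.
\item Let $\sigma$ be an irreducible generic representation of $GL_3(k)$, and apply $\jmath$ to the character of its restriction to $SL_3(k)$. The result is zero if $\sigma$ is essentially square integrable. Otherwise it is the character of a nonzero representation.
\end{enumerate}
\end{lem}

\begin{proof}
By (L2), $\Theta_\phi$ involves only one class. Hence $p_\kappa$ preserves the stable subspaces. The assertions of (2) about $\Tr_G$ and the ordinary transfers follow from (E1)--(E3), once all spaces are graded by the norms of standard characters.

Define $Q$ to be the identity on $\D_{\rm ind}$. On $\D_{\rm ell}$ let it be the orthogonal projection onto the summand belonging to $G$. Then $Q$ preserves $\D_{\le r}$, and $Q\Tr_G=\Tr_G$. By (L2) and (E4), $p_\kappa$ preserves $\D_{\rm ind}$ and restricts to an orthogonal projection of $\D_{\rm ell}$. By (E2) it preserves the summand belonging to $G$. Therefore it commutes with $Q$.

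The datum $G'$ is defined by an element $t\theta$, where $t$ is the value of a fundamental coweight of $\widehat G$ at a root of unity. For $SL_3$ take the coweight vanishing on the short simple root, and a root of unity of order three. For $SO_4$ take either coweight, and $-1$. It follows that each maximal proper Levi subgroup of $\widehat{G'}$ is conjugate to a group $\widehat M^\theta$, where $\widehat M$ is a $\theta$-stable Levi subgroup of $\widehat H$ and $t$ lies in the connected center of $\widehat M$. The group $\widehat M^\theta$ is also a Levi subgroup of $\widehat G$. The data which $G'$ and $G$ induce on $M\rtimes\theta$ differ only by this central element, so their Whittaker normalized transfer factors agree.

Thus a non-discrete parameter $\phi'$ of $G'$ may be regarded as a parameter $\phi$ of $G$, with the same $\rho$, and (E3) gives $\Tr_{G'}\Theta_{\phi'}=\Tr_G\Theta_\phi$. Put $\jmath\Theta_{\phi'}=\Theta_\phi$ in this case, and $\jmath\Theta_{\phi'}=0$ if $\phi'$ is discrete. Now (1) follows from (E4), and (2) is clear for $\jmath$. Part (3) holds because a generic representation of $GL_3(k)$ is a standard module.
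\end{proof}

\subsection{The Trace Formula}
For an isobaric representation $\xi$, put
$$\xi[d]=\xi|\cdot|^{(d-1)/2}\boxplus\xi|\cdot|^{(d-3)/2}\boxplus\dots\boxplus\xi|\cdot|^{(1-d)/2}.$$

\begin{defn}
An isobaric representation $\Pi$ of $GL_8(\A)$ is of \emph{Arthur type} if $\Pi=\boxplus_d\,\xi_d[d]$, where each $\xi_d$ is a self-dual sum of unitary cuspidal representations, and $\xi_d$ has even degree and trivial central character for even $d$. It is \emph{generic} if $\Pi=\xi_1$.
\end{defn}

An isobaric representation is determined by almost all of its Satake parameters \cite{JS}.

Let $S$ be a sufficiently large finite set of places, containing the archimedean ones. Fix a datum $c$ consisting of an infinitesimal character and Satake parameters outside $S$, for $GL_8$. For each of our groups $X$, let $I^X$ and $S^X$ be the parts of the discrete trace formula and of the stable discrete trace formula which map to $c$. These are distributions on $X(F_S)$. The stabilization \cite[X.8.1]{MW3} gives
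\begin{align}
I^G&=S^G+\iota_1\,\mathrm{Tran}\,S^{SO_4}+\iota_2\,\mathrm{Tran}\,S^{PGL_3},\label{tf1}\\
\iota_0I^{\wH}&=\Tr_GS^G+\iota_3\Tr_{SO_4}S^{SO_4}+\iota_4\Tr_{SL_3}S^{SL_3}.\label{tf2}
\end{align}
Here $\mathrm{Tran}$ is ordinary transfer, and all $\iota_i$ are positive. The distribution $I^X$ is a combination of characters of constituents of representations unitarily induced from the discrete spectra of Levi subgroups. The term for $G$ itself in $I^G$ is the trace on the discrete spectrum.

At a fixed level these sums are finite, and transfer preserves boundedness of the level \cite[XI]{MW3}. So \eqref{tf1} and \eqref{tf2} are identities of formal sums of characters, in which finitely many terms contribute to any one class. We apply $p_\kappa$, $Q$ and $\jmath$ to them by taking tensor products over $v\in S$.

\subsection{Main Global Result}

\begin{theorem}\label{th1}
Let $\pi$ be an irreducible representation in the discrete spectrum of $G_2(\A)$. There is a unique representation $\Pi$ of $GL_8(\A)$ of Arthur type such that
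$$[\Pi_v]=[1\oplus\St\circ\phi_{\pi_v}]\qquad\text{for every place }v.$$
If $\Pi$ is generic, then $\phi_{\Pi_v}=1\oplus\St\circ\phi_{\pi_v}$ for every place $v$.
\end{theorem}

\begin{proof}
Take $S$ to contain the ramified places of $\pi$, and let $c$ be the image of the data of $\pi$. Since $\Pi$ is determined by almost all places and $S$ can be enlarged, it is enough to prove the local statements for $v\in S$.

Call a formal sum $D$ of characters \emph{controlled} if $D=0$, or if there is a $\Pi$ of Arthur type, with Satake parameters $c$ almost everywhere, such that each $\sigma$ occurring in $D$ satisfies
$$[\sigma_v]=[\Pi_v],\qquad\text{and also }\ \|\sigma_v\|\le\|\Pi_v\|\ \text{ if $\Pi$ is generic,}$$
for all $v\in S$. There is at most one such $\Pi$, so a linear combination of controlled sums is controlled.

\begin{lem}\label{Hside}
The distribution $I^{\wH}$ is controlled.
\end{lem}

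\begin{proof}
A representation occurring in $I^{\wH}$ is a constituent of one induced from a unitary discrete representation $\Sigma$ of a Levi subgroup $M$ of $H$. The preimage $M_0$ of $M$ in $SO_8$ is a product of general linear groups and a split even orthogonal group.

Pull back to $M_0(\A)$ a form in $\Sigma$ which does not vanish at the identity. Its cuspidal exponents are unchanged, so it is square integrable modulo the center. Hence there is a discrete representation $\Sigma_0$ of $M_0(\A)$ whose local components occur in the pullbacks of the $\Sigma_v$. All constituents of such a pullback are conjugate under $M(F_v)$, and have the same parameter.

By \cite[Theorem 1.5.2]{A2} and \cite{MW1}, $\Sigma_0$ determines a representation $\Pi$ of Arthur type, and its local components lie in the corresponding Arthur packets. The equality of classes follows from (L2). If $\Pi$ is generic, the packets consist of constituents of standard modules with parameter $\phi_{\Pi_v}$. The inequality of norms then follows from (L3).
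\end{proof}

Now put
$$A=S^G+\iota_3\,\jmath S^{SO_4}+\iota_4\,\jmath S^{SL_3}.$$

\begin{lem}\label{Gside}
We have $A=P+R$, where $R$ is controlled, $P$ has nonnegative coefficients, and $\pi_S$ occurs in $P$.
\end{lem}

\begin{proof}
By \cite{LL,HS}, the representations occurring in $S^{SO_4}$, $S^{PGL_3}$ and $S^{SL_3}$ are constituents of restrictions of automorphic representations $\tau_1\otimes\tau_2$ of $GL_2\times GL_2$, or $\sigma$ of $GL_3$, which are unitarily induced from discrete ones.

For $SO_4$ and $PGL_3$, the required $\Pi$ is
$$1\boxplus\Ad\tau_2\boxplus(\tau_1\boxtimes\tau_2)\qquad\text{and}\qquad 1\boxplus1\boxplus\sigma\boxplus\sigma^\vee$$
respectively. These exist, with the expected local components, by \cite{GJ,R}. So $S^{SO_4}$ and $S^{PGL_3}$ are controlled. The terms of $I^G$ attached to proper Levi subgroups are controlled for the same reason, since these subgroups are $GL_2$ and the torus.

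Write $S^{SL_3}=B+B'$. Here $B$ is the trace on the part of the cuspidal spectrum which comes from cuspidal $\sigma$ with no nontrivial self-twist. The packets of such $\sigma$ are stable \cite{HS}, so $B$ is a combination of the characters of the restrictions of the $\sigma_S$, with positive coefficients.

Each $\sigma$ contributing to $B'$ is either not cuspidal, or automorphically induced from a character $\chi$ of a cyclic cubic extension. In the first case $\sigma\boxtimes\sigma^\vee$ is automorphic by \cite{GJ}. In the second case it is the sum of the automorphic inductions of the characters $\chi/\chi^g$, as $g$ runs over the Galois group. In both cases it contains $1$, and removing $1$ gives the required $\Pi$. Thus $B'$ is controlled.

Let $P$ be the sum of the trace on the discrete spectrum of $G$ and of $\iota_4\,\jmath B$. Its coefficients are nonnegative by lemma \ref{local}(3), and it contains $\pi_S$. By \eqref{tf1} and lemma \ref{local}(2), $R=A-P$ is controlled.
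\end{proof}

Let $\kappa=([\pi_v])_{v\in S}$. Apply $Qp_\kappa$ to \eqref{tf2}. By lemma \ref{local} we obtain
\begin{equation}\label{key}
\iota_0\,Q\,p_\kappa I^{\wH}=\Tr_G\bigl(p_\kappa P+p_\kappa R\bigr).
\end{equation}
Here $p_\kappa P\ne0$, and $\Tr_G$ is injective. So $p_\kappa R$ and $p_\kappa I^{\wH}$ cannot both vanish. Both are controlled. Hence $\Pi$ exists and $[\Pi_v]=[\pi_v]$ for $v\in S$.

Suppose that $\Pi$ is generic, and fix $v\in S$. The left side of \eqref{key} involves only characters of norm at most $\|\Pi_v\|$ at $v$. By lemma \ref{local}(2) the same is true of $p_\kappa P+p_\kappa R$, and therefore of $p_\kappa P$. Thus $\|\pi_v\|\le\|\Pi_v\|$.

On the other hand $\Pi_v$ is generic and has class $[\pi_v]$. By (L2) and (L4), it is a constituent of the standard module of $GL_8(F_v)$ with parameter $\rho(\pi_v)$. By (L3) and the inequality just proved, it must be the Langlands quotient. This says that $\phi_{\Pi_v}=\rho(\pi_v)$.
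\end{proof}

\begin{rmk}
The proof used $\pi$ only to know that $p_\kappa P\neq0$. This also holds if $c$ and $\kappa$ come from a cuspidal representation $\sigma$ of $GL_3(\A)$ with no self-twist and no essentially square integrable component. So such a $\sigma$ has an adjoint lift to $GL_8$. Together with \cite[Theorem 1.2]{Ga}, this gives the weak adjoint lift of every cuspidal representation of $GL_3(\A)$, as anticipated there.
\end{rmk}

\section{The Transfer to $GL_7$}\label{s:seven}

\subsection{Notation}
Let $\pi$ and $\Pi$ be as in theorem \ref{th1}. By uniqueness of isobaric decompositions, $\pi$ has a weak transfer $\Pi_0$ to $GL_7$ exactly when $\Pi=1\boxplus\Pi_0$. We write $L^S(s,\pi)$ for the partial standard $L$ function, normalized so that its center is $s=\frac12$.

At an unramified place with residue cardinality $q$, the Satake parameter of $\Pi_v$ has the form
\begin{equation}\label{shape}
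\{1,1,a^{\pm1},b^{\pm1},c^{\pm1}\},\qquad abc=1.
\end{equation}
We use two consequences.
\begin{itemize}
\item[(S1)] If two of the three inverse pairs are $x^{\pm1}$ and $x'^{\pm1}$, then the third is $(xx')^{\pm1}$ or $(x/x')^{\pm1}$.
\item[(S2)] If $-1$ occurs in \eqref{shape}, then the multiset is stable under negation. Indeed, it is then $\{1,1,-1,-1,\pm b,\pm b^{-1}\}$.
\end{itemize}
We also use the bound of Jacquet and Shalika \cite{JS}: the Satake eigenvalues of each $\xi_d$ have absolute value strictly between $q^{-1/2}$ and $q^{1/2}$.

\subsection{Main Result}

\begin{theorem}\label{th2}
\begin{enumerate}
\item If $\Pi$ is not generic, then $\Pi=1\boxplus\Pi_0$, where $\Pi_0$ is one of
$$1[7],\qquad 1[3]\boxplus\xi[2],\qquad \Ad\xi\boxplus\xi[2],\qquad \omega_{\xi'}\boxplus\xi'[3].$$
Here $\xi$ and $\xi'$ are sums of unitary cuspidal representations, of total degree two. The central character of $\xi$ is trivial, and $\omega_{\xi'}$ is that of $\xi'$. Almost all Satake parameters of $\xi'$ are among $\{1,1\}$, $\{1,-1\}$ and $\{e^{\pm2\pi i/3}\}$.
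\item If $\Pi$ is generic, exactly one of the following holds: $\Pi=1\boxplus\Pi_0$ for some $\Pi_0$, or $L^S(s,\pi)$ has a simple zero at $s=1$.
\item If $\pi_u$ is the Steinberg representation at some finite place $u$, then $\Pi=1\boxplus\Pi_0$ with $\Pi_0$ cuspidal, and $\phi_{\Pi_{0,v}}=\St\circ\phi_{\pi_v}$ for every place $v$.
\end{enumerate}
\end{theorem}

The list in (1) consists of the four non-tempered families predicted by Arthur; compare \cite{GG}.

\begin{proof}
(1) The trivial representation gives $\Pi_0=1[7]$. If $\pi$ is not trivial, then no $\pi_v$ is trivial, by strong approximation. By the description of the unitary dual in \cite{Mu}, the entries of \eqref{shape} then have absolute value at most $q$. Hence $\xi_d$ is absent for $d\ge4$. Let $n_d$ be the degree of $\xi_d$. As $n_2$ is even, there are five possibilities for $(n_1,n_2,n_3)$. Note that $\xi_2[2]$ has no Satake eigenvalue of absolute value $1$.

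The case $(0,4,0)$ is impossible, since $1$ occurs in \eqref{shape}.

In the case $(5,0,1)$ we may assume that $|a|=q$. Then $|b|,|c|>q^{-1/2}$, which contradicts $abc=1$.

In the case $(1,2,1)$, the two entries $1$ must be the Satake parameters of the characters $\xi_1$ and $\xi_3$. So these are trivial, and $\Pi_0=1[3]\boxplus\xi_2[2]$.

In the case $(4,2,0)$, let $\alpha^{\pm1}$ be the parameter of $\xi_2$. Apply (S1) with $x=\alpha q^{1/2}$ and $x'=\alpha q^{-1/2}$. The third pair belongs to $\xi_1$, so it is not $q^{\pm1}$. Therefore $\xi_1$ has parameter $\{1,1,\alpha^{\pm2}\}$, and $\xi_1=1\boxplus\Ad\xi_2$ by \cite{GJ}.

In the case $(2,0,2)$, the parameter of $\xi_3$ is $\alpha^{\pm1}$ or $\{1,-1\}$. Suppose the former, and apply (S1) to $\alpha q$ and $\alpha q^{-1}$. We find that $\alpha^{\pm1}$, together with the parameter of $\xi_1$, makes up $\{1,1,\alpha^{\pm2}\}$. This forces $\alpha^3=1$, and then $\xi_1$ has parameter $\{1,1\}$. In the latter case, (S1) applied to $q$ and $-q^{-1}$ shows that $\xi_1$ has parameter $\{1,-1\}$. Hence $\xi_1=1\boxplus\omega_{\xi_3}$.

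(2) We have $L^S(s,\pi)=L^S(s,\Pi)/\zeta^S(s)$. The $L$ function of a nontrivial unitary cuspidal representation is finite and nonzero at $s=1$ \cite{JS0}. So the order of the pole of $L^S(s,\pi)$ at $s=1$ is $m-1$, where $m$ is the number of trivial summands of $\Pi$.

(3) The representation $\St\circ\phi_{\pi_u}$ is the seven dimensional irreducible representation of $SL_2(\C)$. Its class contains $|\cdot|^3$. In the list of part (1) this happens only for $1[7]$, and then $\pi$ is trivial. So $\Pi$ is generic. By theorem \ref{th1},
$$\Pi_u=\Delta_7\boxplus1,$$
where $\Delta_7$ is the Steinberg representation of $GL_7(F_u)$. It follows that either $\Pi$ is cuspidal, or $\Pi=\chi\boxplus\Pi_0$ with $\Pi_0$ cuspidal on $GL_7$ and $\chi^2=1$.

In the second case (S2) shows that $\Pi\otimes\chi\cong\Pi$. Comparing the summands of degree one gives $\chi=\chi^2=1$. The statement about local parameters then follows from theorem \ref{th1}.

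It remains to show that $\Pi$ is not cuspidal. Suppose that it is. By \eqref{shape} it is self-dual with trivial central character. Number the simple roots of $E_8$ as in \cite{GH}, and let $P_2=M_2N_2$ be the maximal parabolic subgroup attached to $\alpha_2$. The quotient of $M_2$ by its center is $PGL_8$, so we may regard $\Pi$ as a cuspidal representation of $M_2(\A)$. Let $\varpi_2$ be the second fundamental weight. Form the Eisenstein series attached to the normalized induction of $\Pi\otimes|\varpi_2|^s$.

Its constant term along $P_2$ is $f+M(s)f$. For $f$ unramified outside $S$, the operator $M(s)$ is the product of the local operators at $S$ and of
\begin{equation}\label{constant}
\frac{L^S(s,\Pi,\wedge^3)\,L^S(2s,\Pi,\wedge^2)\,L^S(3s,\Pi)}
{L^S(1+s,\Pi,\wedge^3)\,L^S(1+2s,\Pi,\wedge^2)\,L^S(1+3s,\Pi)};
\end{equation}
see \cite{Sha}. As representations of $G_2(\C)$, both $\wedge^3V\oplus V$ and $V\otimes V$ are the sum of two trivial representations, three copies of $\St$, and the irreducible representations of dimensions $14$ and $27$. Hence
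$$L^S(s,\Pi,\wedge^3)=\frac{L^S(s,\Pi\times\Pi)}{L^S(s,\Pi)}.$$
This function has a pole at $s=1$, and it is finite and nonzero at $s=2$. The other four factors in \eqref{constant} converge absolutely near $s=1$, by the bounds of \cite{LRS}. At each $v\in S$, a section supported in the open cell can be chosen so that the local operator, evaluated at one point, is a nonzero constant. Thus the Eisenstein series has a pole at $s=1$.

By Langlands' theory \cite[IV.3.11]{MW2} the pole is simple and the residues are square integrable. They form a nonzero unitary quotient of the induced representation at $s=1$. Since $\Pi_u$ is tempered, the Langlands quotient of the representation induced from $\Pi_u\otimes|\varpi_2|$ is therefore unitary. This contradicts proposition \ref{sign}, which is proved in section \ref{s:sign}.
\end{proof}

\section{The $L$ functions}\label{s:L}

Let $\tau$ be a unitary cuspidal representation of $GL_n(\A)$, and let $\psi$ be a nontrivial character of $F\backslash\A$. Define
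$$L(s,\pi\times\tau)=\prod_vL(s,(\St\circ\phi_{\pi_v})\otimes\phi_{\tau_v}),\qquad
\varepsilon(s,\pi\times\tau)=\prod_v\varepsilon(s,(\St\circ\phi_{\pi_v})\otimes\phi_{\tau_v},\psi_v),$$
where the products are over all places.

\begin{theorem}\label{th3}
For every $\pi$ in the discrete spectrum of $G_2(\A)$, and every $n$ and $\tau$, the function $L(s,\pi\times\tau)$ continues meromorphically to $\C$, and
$$L(s,\pi\times\tau)=\varepsilon(s,\pi\times\tau)\,L(1-s,\pi\times\tau^\vee).$$
If $\Pi$ is generic, then $L(s,\pi\times\tau)=L(s,\Pi\times\tau)/L(s,\tau)$. If $\pi$ has a Steinberg component, then $L(s,\pi\times\tau)$ is entire, unless $\tau\cong\Pi_0|\cdot|^{it}$ for some real $t$.
\end{theorem}

\begin{proof}
For large $S$ we have $L^S(s,\pi\times\tau)=L^S(s,\Pi\times\tau)/L^S(s,\tau)$, which gives the continuation. By theorem \ref{th1} and (L1),
$$\gamma(s,\Pi_v\times\tau_v,\psi_v)=\gamma(s,\tau_v,\psi_v)\,\gamma(s,(\St\circ\phi_{\pi_v})\otimes\phi_{\tau_v},\psi_v)$$
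at every place. Divide the functional equation of $L^S(s,\Pi\times\tau)$ by that of $L^S(s,\tau)$. The result is
$$L^S(s,\pi\times\tau)=\prod_{v\in S}\gamma(s,(\St\circ\phi_{\pi_v})\otimes\phi_{\tau_v},\psi_v)\;L^S(1-s,\pi\times\tau^\vee).$$
This is the stated equation, because $\St$ is self-dual. The remaining assertions follow from the equalities of parameters in theorems \ref{th1} and \ref{th2}, and from the known poles of Rankin--Selberg $L$ functions \cite[Appendice]{MW1}.
\end{proof}

\section{Calculation of a signature}\label{s:sign}

Let $k$ be a $p$-adic field, and let $K$ be the group of integral points of $E_8$. Regard $\Delta_7\boxplus1$ as a representation of $M_2(k)$. Let $X(s)$ be the normalized induction of $(\Delta_7\boxplus1)\otimes|\varpi_2|^s$ to $E_8(k)$. For $s>0$ it is a standard module.

\begin{prop}\label{sign}
The Langlands quotient of $X(1)$ is not unitary.
\end{prop}

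\subsection{Tools}
We recall some facts about representations with Iwahori fixed vectors and real central character $\nu$, from \cite{KL,BM}. Let $\mathfrak g$ be the dual Lie algebra and put $\mathfrak g(\nu)=\{x:[\nu,x]=x\}$. The parameter of an irreducible representation $J$ includes a nilpotent element of $\mathfrak g(\nu)$. Write $\mathcal O(J)$ for its adjoint orbit.

\begin{itemize}
\item[(K1)] Let $J$ be the Langlands quotient of a standard module, with nilpotent element $e$. Every other constituent $J'$ has $\mathcal O(J)$ in the boundary of $\mathcal O(J')$. There is no other constituent if the orbit of $e$ under the centralizer of $\nu$ is open in $\mathfrak g(\nu)$. The same holds for Levi subgroups.

\item[(K2)] The Springer correspondence attaches to each nilpotent orbit $\mathcal O$, with its trivial local system, a $K$-type $\mu(\mathcal O)$ with Iwahori fixed vectors. If $\mu(\mathcal O)$ occurs in $J$, then $\mathcal O(J)\subset\overline{\mathcal O}$.

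\item[(K3)] Suppose that $\mathcal O$ is regular in the dual of a Levi subgroup $L$. The representation induced from the Steinberg representation of $L$ contains $\mu(\mathcal O)$ exactly once. It is irreducible if the centralizers of the elements of $\mathcal O$ are connected.
\end{itemize}

In $E_8$, the orbits $A_6$ and $A_6+A_1$ have dimensions $210$ and $212$, and the centralizers for $A_6$ are connected \cite[13.1]{C}. Put $\mu_0=\mu(A_6)$ and $\mu_1=\mu(A_6+A_1)$.

By induction in stages, $X(s)$ is induced from an unramified twist of the Steinberg representation of a Levi subgroup $L\subset M_2$ of type $A_6$. Its nilpotent element $e$ lies in the orbit $A_6$. Its central character is
$$\nu_s=\rho_{A_6}+s\varpi_2,$$
where $\rho_{A_6}$ is the half sum of the positive roots of $L$. We normalize roots to have square length $2$.

\subsection{Reducibility}

\begin{lem}\label{red}
The representation $X(s)$ is irreducible for $0\le s<1$, $s\ne\frac13$. The type $\mu_1$ occurs in no constituent of $X(1)$ other than the Langlands quotient.
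\end{lem}

\begin{proof}
For $s=0$ use (K3). Let $s>0$, and complete $e$ to an $\mathfrak{sl}_2$-triple $(e,2\rho_{A_6},f)$. The centralizer of $f$ in $\mathfrak g(\nu_s)$ is a complement to the tangent space of the orbit of $e$. Write $S_n$ for the $n$ dimensional irreducible representation of $\mathfrak{sl}_2$. The complement has one basis vector for each summand $S_n$ of the $j$-eigenspace of $\varpi_2$ with $js=(n+1)/2$.

For $j=1,2,3$ these eigenspaces are
$$\wedge^3(S_7\oplus S_1),\qquad \wedge^2(S_7\oplus S_1)=S_{11}\oplus2S_7\oplus S_3,\qquad S_7\oplus S_1.$$
Thus the only solution with $0<s<1$ is $s=\frac13$, and it comes from the summand $S_1$ with $j=3$. The first statement follows from (K1).

Suppose that $\mu_1$ occurs in another constituent $J'$ of $X(1)$. By (K1) and (K2), $\mathcal O(J')$ has dimension greater than $210$ and lies in the closure of $A_6+A_1$. Since orbits have even dimension, it equals $A_6+A_1$. This orbit is regular in the Levi subalgebra attached to $\alpha_3$. Hence $\nu_1$ is conjugate under the Weyl group to $\rho_{A_6+A_1}+t\varpi_3$ for some $t$, and $t\in\Q$ because $\nu_1$ is rational. Now
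$$|\rho_{A_6}|^2=28,\qquad|\rho_{A_6+A_1}|^2=\tfrac{57}2,\qquad|\varpi_2|^2=8,\qquad|\varpi_3|^2=14.$$
Comparing lengths gives $36=\frac{57}{2}+14t^2$, so $t^2=\frac{15}{28}$. This has no rational solution.
\end{proof}

\subsection{Final calculation}

\begin{proof}[Proof of proposition \ref{sign}]
Realize all $X(s)$ on the same representation of $K$. As $\Delta_7\boxplus1$ is self-dual, the standard intertwining operator maps $X(s)$ to $X(-s)$. For $s>0$ it is holomorphic, and its image is the Langlands quotient. The type $\mu_0$ occurs once, and by (K1) and (K2) it lies in that quotient. So we may normalize the operator to be the identity on $\mu_0$. Call the result $\mathcal A(s)$.

The leading Laurent coefficient of $\mathcal A(s)$ at $s=0$ is a nonzero endomorphism of the irreducible representation $X(0)$, hence a scalar. Looking at $\mu_0$, we see that $\mathcal A(s)$ is holomorphic at $0$ and $\mathcal A(0)=1$.

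For $s>0$ the form $\langle\mathcal A(s)\,\cdot\,,\cdot\,\rangle$ is, up to a scalar, the only invariant sesquilinear form on the Langlands quotient. It is positive on $\mu_0$, so it is Hermitian. Let
$$d(s)=\det\bigl(\mathcal A(s)\mid\Hom_K(\mu_1,X(s))\bigr).$$
This function is real and analytic on $[0,1]$, and $d(0)=1$. By lemma \ref{red} it has no zero in $[0,1]$ except possibly at $s=\frac13$. We claim that it has a simple zero there.

Factor the intertwining operator into rank one operators, indexed by the reduced roots of the center of $L$ in $N_2$. For $s>0$ each of them is holomorphic. The summand $S_1$ with $j=3$ is spanned by a root vector, for a root $\beta$ orthogonal to the roots of $L$. The rank one Levi subgroup containing $L$ and $\be\!ta$ has type $A_6+A_1$, since $A_7$, $D_7$ and $E_7$ contain no root orthogonal to $A_6$.

At $s=\frac13$, the complement in the proof of lemma \ref{red} is spanned by this one root vector. By (K1), applied in the other rank one Levi subgroups, the other rank one operators are invertible at $s=\frac13$.

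The operator attached to $\beta$ is induced from the operator on the unramified principal series of the factor $A_1$, at the parameter $\langle\nu_s,\beta\rangle=3s$. At $3s=1$ that operator is nonzero on the spherical type and has a simple zero on the Steinberg type. So the order of the zero of $d(s)$ at $\frac13$ is the multiplicity of $\mu_1$ in the representation induced from the Steinberg representation of $A_6+A_1$. By (K3) this multiplicity is one, which proves the claim.

It follows that $d(1)<0$. The invariant Hermitian form on the Langlands quotient of $X(1)$ is therefore positive on $\mu_0$ and has a negative direction on $\mu_1$. Hence that quotient is not unitary.
\end{proof}

\begin{thebibliography}{CKPSS}

\bibitem[ABV]{ABV} J. Adams, D. Barbasch, D. Vogan, \emph{The Langlands classification and irreducible characters for real reductive groups}, Progr. Math. 104, 1992.

\bibitem[A1]{A1} J. Arthur, On local character relations, Selecta Math. 2 (1996).

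\bibitem[A2]{A2} J. Arthur, \emph{The endoscopic classification of representations}, AMS Colloq. Publ. 61, 2013.

\bibitem[AG]{AG} H. Atobe, W. T. Gan, A. Ichino, T. Kaletha, A. M\'inguez, S. W. Shin, Local intertwining relations and co-tempered $A$-packets of classical groups, arXiv:2410.13504.

\bibitem[BC]{BC} D. Barbasch, D. Ciubotaru, Whittaker unitary dual of affine graded Hecke algebras of type $E$, Compos. Math. 145 (2009).

\bibitem[BM]{BM} D. Barbasch, A. Moy, A unitarity criterion for $p$-adic groups, Invent. Math. 98 (1989).

\bibitem[BW]{BW} A. Borel, N. Wallach, \emph{Continuous cohomology, discrete subgroups, and representations of reductive groups}, 2nd ed., AMS, 2000.

\bibitem[C]{C} R. Carter, \emph{Finite groups of Lie type}, Wiley, 1985.

\bibitem[CG]{CG} G. Chenevier, W. T. Gan, Triality and functoriality, arXiv:2510.21169.

\bibitem[CD]{CD} F. \c{C}i\c{c}ek, G. Davidoff, S. Dijols, T. Hammonds, A. Pollack, M. Roy, The completed standard $L$-function of modular forms on $G_2$, arXiv:2104.09448.

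\bibitem[CKPSS]{CKPSS} J. Cogdell, H. Kim, I. Piatetski-Shapiro, F. Shahidi, Functoriality for the classical groups, Publ. Math. IH\'ES 99 (2004).

\bibitem[DPW]{DPW} T. Du, Z. Peng, H. Wang, The triality of the twisted discrete trace formula for $PGSO(8)$, arXiv:2603.18763.

\bibitem[Ga]{Ga} W. T. Gan, Triality and adjoint lifting for $GL(3)$, arXiv:2512.08307.

\bibitem[GG]{GG} W. T. Gan, N. Gurevich, CAP representations of $G_2$ and the spin $L$-function of $PGSp_6$, Israel J. Math. 170 (2009).

\bibitem[GS1]{GS1} W. T. Gan, G. Savin, The local Langlands conjecture for $G_2$, arXiv:2209.07346.

\bibitem[GS2]{GS2} W. T. Gan, G. Savin, A theory of $\gamma$-factors for $G_2\times GL_r$, arXiv:2308.12561.

\bibitem[GJ]{GJ} S. Gelbart, H. Jacquet, A relation between automorphic representations of $GL(2)$ and $GL(3)$, Ann. Sci. \'ENS 11 (1978).

\bibitem[GH]{GH} D. Ginzburg, J. Hundley, A doubling integral for $G_2$, arXiv:1210.3885.

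\bibitem[GRS]{GRS} D. Ginzburg, S. Rallis, D. Soudry, A tower of theta correspondences for $G_2$, Duke Math. J. 88 (1997).

\bibitem[GuS]{GuS} N. Gurevich, A. Segal, Rankin--Selberg integral with non-unique model for the standard $L$-function of $G_2$, arXiv:1207.5296.

\bibitem[HD]{HD} C. Halleck-Dub\'e, The weighted fundamental lemma for non-split groups, arXiv:2611.26750.

\bibitem[HS]{HS} K. Hiraga, H. Saito, On $L$-packets for inner forms of $SL_n$, Mem. AMS 215 (2012).

\bibitem[JS0]{JS0} H. Jacquet, J. Shalika, A non-vanishing theorem for zeta functions of $GL_n$, Invent. Math. 38 (1976).

\bibitem[JS]{JS} H. Jacquet, J. Shalika, On Euler products and the classification of automorphic representations I, II, Amer. J. Math. 103 (1981).

\bibitem[KL]{KL} D. Kazhdan, G. Lusztig, Proof of the Deligne--Langlands conjecture for Hecke algebras, Invent. Math. 87 (1987).

\bibitem[K]{K} H. Kim, Langlands--Shahidi method and poles of automorphic $L$-functions: application to exterior square $L$-functions, Canad. J. Math. 51 (1999).

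\bibitem[LL]{LL} J.-P. Labesse, R. Langlands, $L$-indistinguishability for $SL(2)$, Canad. J. Math. 31 (1979).

\bibitem[LRS]{LRS} W. Luo, Z. Rudnick, P. Sarnak, On the generalized Ramanujan conjecture for $GL(n)$, Proc. Sympos. Pure Math. 66 (1999).

\bibitem[Me]{Me} P. Mezo, Tempered spectral transfer in the twisted endoscopy of real groups, J. Inst. Math. Jussieu 15 (2016).

\bibitem[MW1]{MW1} C. M\oe glin, J.-L. Waldspurger, Le spectre r\'esiduel de $GL(n)$, Ann. Sci. \'ENS 22 (1989).

\bibitem[MW2]{MW2} C. M\oe glin, J.-L. Waldspurger, \emph{Spectral decomposition and Eisenstein series}, Cambridge, 1995.

\bibitem[MW3]{MW3} C. M\oe glin, J.-L. Waldspurger, \emph{Stabilisation de la formule des traces tordue}, Progr. Math. 316, 317, 2016.

\bibitem[MW4]{MW4} C. M\oe glin, J.-L. Waldspurger, La formule des traces locale tordue, Mem. AMS 251 (2018).

\bibitem[Mu]{Mu} G. Mui\'c, The unitary dual of $p$-adic $G_2$, Duke Math. J. 90 (1997).

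\bibitem[R]{R} D. Ramakrishnan, Modularity of the Rankin--Selberg $L$-series, and multiplicity one for $SL(2)$, Ann. of Math. 152 (2000).

\bibitem[Se1]{Se1} A. Segal, A family of new-way integrals for the standard $\mathcal L$-function of cuspidal representations of the exceptional group of type $G_2$, arXiv:1501.05558.

\bibitem[Se2]{Se2} A. Segal, The degenerate Eisenstein series attached to the Heisenberg parabolic subgroups of quasi-split forms of $Spin_8$, arXiv:1602.01610.

\bibitem[Sha]{Sha} F. Shahidi, \emph{Eisenstein series and automorphic $L$-functions}, AMS Colloq. Publ. 58, 2010.

\bibitem[She]{She} D. Shelstad, $L$-indistinguishability for real groups, Math. Ann. 259 (1982).

\bibitem[Shi]{Shi} S. W. Shin, Weak transfer from classical groups to general linear groups, Essent. Number Theory 3 (2024).

\bibitem[T]{T} Y. Takanashi, Endoscopic description of the local Langlands correspondence for $G_2$, arXiv:2609.19439.

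\bibitem[X]{X} B. Xu, Arthur packets for quasisplit $GSp(2n)$ and $GO(2n)$ over a $p$-adic field, 2024.

\bibitem[Z]{Z} A. Zelevinsky, Induced representations of reductive $p$-adic groups II, Ann. Sci. \'ENS 13 (1980).

\end{thebibliography}

\end{document}
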